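\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Aff}{\mathbb A}
\newcommand{\GG}{\mathbb G}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\can}{\mathrm{can}}
\newcommand{\sEnd}{\mathcal{E}\mathit{nd}}
\DeclareMathOperator{\spec}{Spec}
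\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title{A bottom-up characterization of regular stacks with finite inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

What must be added to a variety $X$ in order to specify a smooth stack $\X$ with coarse space $X$? Geraschenko and Satriano \cite[Theorem 1]{GS} answered this for separated tame Deligne-Mumford stacks over a field with trivial generic stabilizer. Such a stack is recovered from $X$ and its ramification divisor by root stack and canonical stack constructions. In characteristic $p$, these hypotheses exclude examples as basic as the quotient of a vector space by $\ZZ/p$ or by $\alpha_p$. We show that a bottom-up description exists for every regular stack with finite inertia, once the usual root construction, which is attached to $\GG_m$, is joined by one attached to $\GG_a$. The stabilizers may be wild or non-reduced, the generic stabilizer may be non-trivial, and the base may have mixed characteristic.

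Fix an excellent Noetherian scheme $S$, such as the spectrum of a field or of $\ZZ$. Stacks are algebraic, quasi-separated, and of finite type over $S$, apart from evident base changes. An open substack is \emph{big} if its complement has codimension at least $2$. Let $\X$ be a connected regular stack with finite inertia and coarse space $\pi\colon\X\to X$. Its \emph{ramification divisor} $D\subseteq X$ is the union of the finitely many prime divisors $D_i$ near whose generic points $\pi$ is not a gerbe. Write $e_i$ for the ramification index of $\pi$ over $D_i$. Write $G_i$ and $p_i$ for the geometric stabilizer and the residue characteristic at the generic point of $D_i$, and $G_\eta$ for the geometric generic stabilizer. Set
\[
 \Delta=\sum_i\frac1{e_i}D_i,\qquad m=\max_i\ v_{p_i}\bigl(|G_i|/|G_\eta|\bigr).
\]
Here $|G|$ is the order of the finite group scheme $G$, and the maximum is taken over those $i$ for which $G_i$ is not linearly reductive. If there are none, $m=0$.

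Three constructions appear in the theorem, and all are defined in the next section. The \emph{multiplicative root} $\sqrt{\Delta/X}$ is the universal normal stack on which the $\QQ$-Cartier $\QQ$-divisor $\Delta$ becomes Cartier. The additive analogue of a Cartier divisor is a principal part, that is, a rational function modulo regular functions. A \emph{polar module} $M$ on a normal stack $\Y$ is a coherent sheaf of fractional principal parts, and the \emph{additive root} $\sqrt{M/\Y}$ is the universal normal stack on which they become honest principal parts. Finally, let $\Y$ have coarse space $X$, and let $\cG$ be a gerbe over a big open substack of $\Y$, for instance $\Y$ itself. A \emph{canonical stack} $\cG^\can$ is a regular stack with finite inertia and coarse space $X$ which agrees with $\cG$ over a big open subspace of $X$. We will see that there is at most one, and that it maps to $\Y$.

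\begin{theorem}\label{thm:main}
Let $\X$ be a connected regular stack with finite inertia, and let $X$, $\Delta$, and $m$ be as above. Then $\Delta$ is $\QQ$-Cartier, and $\pi$ lifts to morphisms $f_j\colon\X\to\Y_j$, where
\[
 \Y_0=\sqrt{\Delta/X},\qquad \Y_{j+1}=\sqrt{M_j/\Y_j},
\]
and the polar module $M_j$ is the torsion subsheaf of $R^1f_{j*}\cO_\X$. This tower commutes with smooth base change on $X$.

If $\X$ has trivial generic stabilizer, then $\Y_m$ has a unique canonical stack, and $\pi$ is the composition
\[
 \X\cong\Y_m^\can\to\Y_m\to\cdots\to\Y_1\to\sqrt{\Delta/X}\to X.
\]
For an arbitrary generic stabilizer, $f_m$ restricts to a gerbe $\cG$ over a big open substack of $\Y_m$. This gerbe has a unique canonical stack, and $\X\cong\cG^\can$.
\end{theorem}

In characteristic $p$, each additive root in the tower is locally given by a system of equations $x_i^p-\sum_l\lambda_{il}x_l=b_i$ (Theorem \ref{thm:local}). The bound $m$ on the number of additive roots is sharp (Example \ref{eg:sharp}). We record three consequences.

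\begin{corollary}\label{cor:determined}
If $\X$ has trivial generic stabilizer, it is determined by $X$, $\Delta$, and the restrictions of $M_0,\dots,M_{m-1}$ over any neighborhood of the generic points of $D$.
\end{corollary}

\begin{corollary}\label{cor:curves}
Let $X$ be a connected regular one-dimensional scheme of finite type over $S$. The regular stacks with finite inertia, trivial generic stabilizer, and coarse space $X$ are exactly the stacks obtained from $X$ by one multiplicative root followed by finitely many additive roots.
\end{corollary}

\begin{corollary}\label{cor:group}
Let $k$ be algebraically closed. Suppose finite $k$-group schemes $G$ and $G'$ act on $V=\spec k[[x_1,\dots,x_n]]$, fixing the closed point and acting freely on a big open subscheme. If $V/G\cong V/G'$ over $k$, then $[V/G]\cong[V/G']$ and $G\cong G'$.
\end{corollary}

\begin{remark}
A connected regular separated stack with trivial generic stabilizer has finite inertia (Lemma \ref{lem:separated}). So Theorem \ref{thm:main} applies under the hypotheses of \cite[Theorem 1]{GS} with the words ``tame Deligne-Mumford'' replaced by ``algebraic''. Under the original hypotheses, $m=0$. The root stacks used in \cite{GS} agree with $\sqrt{\Delta/X}$ where $X$ and $D$ are regular, so the factorizations given there follow from Theorems \ref{thm:main} and \ref{thm:purity}. We take roots before passing to a canonical stack because $X^\can$ need not exist (Example \ref{eg:nocan}).
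\end{remark}

\begin{remark}[Earlier work]
Reconstruction results for tame Deligne-Mumford stacks also appear in \cite{ADIMOP}. For tame Artin stacks, the root stack structure in codimension $1$ and the extension of morphisms across codimension $2$ are treated by Bresciani--Vistoli \cite{BV}, Jeon \cite{Jeon}, and Ito--Olander \cite[\S4]{IO}. For Deligne-Mumford targets, extension theorems are due to Abramovich--Vistoli \cite[Lemma 2.4.1]{AV} and Han--Kass--Satriano \cite{HKS}.

The closest wild results are those of Kobin \cite{Kobin1,Kobin2}. He describes Deligne-Mumford curves near points with cyclic or cyclic-by-tame stabilizer using Artin--Schreier--Witt root stacks, and notes in \cite[\S1.3]{Kobin2} that higher dimension and non-cyclic wild inertia remain to be treated. Theorem \ref{thm:main} covers both. Corollary \ref{cor:group} answers the question of Liedtke, Martin, and Matsumoto \cite[\S1.3]{LMM} of whether a quotient singularity determines its group scheme, which they settled in the \'etale and linearly reductive cases and for most rational double points. They also ask whether the action is unique, and we make no claim about that.
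\end{remark}

\section*{Background and preliminary results}

We use the Keel--Mori theorem in the following form \cite{KM}, \cite[\S6]{Rydh}. A stack $\Z$ with finite inertia has a coarse space $Z$ of finite type over $S$. The morphism $\Z\to Z$ is a proper universal homeomorphism with finite diagonal, it pushes $\cO_\Z$ forward to $\cO_Z$, and its formation commutes with flat base change. \'Etale locally on $Z$, there is a finite locally free surjection $T\to\Z$ from an affine scheme. Globally, there is a finite surjection from a scheme, not necessarily flat \cite[Theorem 2.7]{EHKV}.

Suppose $\Z$ is normal. Then so is $Z$, and for a flat cover $T$ as above, the finite morphism $T\to Z$ preserves codimension by going down. Hence an open subspace of $Z$ is big if and only if its preimage in $\Z$ is big. By a \emph{chart} of a normal stack we mean a smooth morphism to it from the spectrum of a domain. We call a morphism \emph{dominant} if it takes generic points to generic points.

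\begin{lemma}\label{lem:isom}
Let $\Z$ have finite inertia and coarse space $Z$, and let $g,g'\colon\cT\to\Z$ be $Z$-morphisms. An isomorphism $g\cong g'$ over an open substack $j\colon\cU\to\cT$ extends uniquely to $\cT$ if either $j_*\cO_\cU=\cO_\cT$, or $\cT$ is normal and $\cU$ is dense.
\end{lemma}
\begin{proof}
The morphism $\Isom(g,g')\to\cT$ is finite. In the first case, its sections over $\cU$ extend uniquely because it is affine. In the second, the closure of a section is finite and birational over $\cT$, so it maps isomorphically to $\cT$.
\end{proof}

We begin with canonical stacks. Their uniqueness comes from the following purity theorem. Its proof adapts Moret-Bailly's argument for torsors under finite flat group schemes \cite{MB,Marrama}. It rests on Auslander's criterion \cite[Theorem 1.3]{Auslander}: a finite reflexive module $B$ over a regular local ring is free if $\End(B)$ is isomorphic to a direct sum of copies of $B$.

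\begin{theorem}\label{thm:purity}
Let $\Z$ be a stack with finite inertia and coarse space $Z$. Let $\cV$ be a regular stack over $Z$, and let $\cU\subseteq\cV$ be a big open substack. Then restriction $\Hom_Z(\cV,\Z)\to\Hom_Z(\cU,\Z)$ is an equivalence.
\end{theorem}
\begin{proof}
The functor is fully faithful by Lemma \ref{lem:isom}, so by descent it is enough to construct extensions smooth locally on $\cV$. We may assume that $\cV=V$ and $Z$ are affine schemes, and that there is a finite locally free surjection $\rho\colon T\to\Z$ of constant degree $d$ with $T$ affine. Put $\cE=\rho_*\cO_T$. Since $T$ is finite over $Z$, we may shrink $Z$ so that $\rho^*\cE$ is free. The projection formula gives
\begin{equation}\label{eq:end}
 \sEnd(\cE)\cong\cE^\vee\otimes\rho_*\cO_T\cong\rho_*\rho^*\cE^\vee,
\end{equation}
and therefore $\sEnd(\cE)\cong\cE^{\oplus d}$.

Write $U=\cU$, and let $g\colon U\to\Z$ be a $Z$-morphism. Put $U'=U\times_\Z T$ and $B=\Gamma(U',\cO)=\Gamma(U,g^*\cE)$. As $U$ is big, $B$ is a finite reflexive $\cO(V)$-module, and
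\[
 \End(B)=\Gamma(U,g^*\sEnd(\cE))\cong B^{\oplus d}.
\]
By Auslander's criterion, $V'=\spec B$ is finite locally free of degree $d$ over $V$. Its restriction to $U$ is $U'$. Since $T$ and $Z$ are affine, $U'\to T$ extends to a $Z$-morphism $V'\to T$.

We obtain $V'\to\Z$ together with a descent datum over $U'\times_UU'$. The scheme $V'\times_VV'$ is flat over $V$, so the first case of Lemma \ref{lem:isom} extends this datum to $V'\times_VV'$. Uniqueness on the triple product gives the cocycle condition. Thus $V'\to\Z$ descends to an extension of $g$.
\end{proof}

Let $\Y$ be a normal stack with finite inertia and coarse space $X$, and let $\cG$ be a gerbe over a big open substack of $\Y$. A \emph{canonical stack} of $\cG$ is a regular stack $\cG^\can$ with finite inertia and coarse space $X$, together with an $X$-isomorphism to $\cG$ over a big open subspace of $X$. By Theorem \ref{thm:purity}, it maps to $\Y$. Given two canonical stacks, the theorem extends their identification over a big open subspace in both directions, and shows that the extensions are mutually inverse. So $\cG^\can$ is unique up to an isomorphism which is itself unique up to unique $2$-isomorphism. When $\cG=\Y$ is a Deligne-Mumford stack with tame quotient singularities, $\Y^\can$ is therefore the canonical stack of \cite{Vistoli,FMN,GS}.

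\medskip

We turn to roots. Let $A$ be $\GG_m$ or $\GG_a$. We write its group law additively, so that $x-\alpha$ means $x/\alpha$ when $A=\GG_m$. For a normal domain $R$, let $K$ be its fraction field, $\bar K$ an algebraic closure, and $\bar R$ the integral closure of $R$ in $\bar K$. We use similar notation for $R'$. The group of \emph{fractional $A$-divisors} is
\[
 Q_A(R)=\bigl(A(\bar K)/A(\bar R)\bigr)^{\Aut(\bar K/K)}.
\]
It contains $A(K)/A(R)$, whose elements we call \emph{Cartier}. An inclusion $R\subseteq R'$ of normal domains induces $Q_A(R)\to Q_A(R')$. By invariance, this map does not depend on the embedding $\bar K\to\bar K'$.

Taking norms shows that $Q_{\GG_m}(R)=(K^\times/R^\times)\otimes\QQ$. An element of $Q_{\GG_a}(R)$, which we call a \emph{fractional principal part}, is given by an algebraic function whose conjugates differ from it by integral functions. We set
\[
 W(R)=Q_{\GG_a}(R)\big/(K/R).
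\]
This $R$-module vanishes if $R\supseteq\QQ$, as one sees by averaging conjugates.

Let $\delta_1,\dots,\delta_r\in Q_A(R)$ be represented by $\alpha_1,\dots,\alpha_r\in A(\bar K)$. Let $H=A^r$ have coordinates $x_i$, and put $u_i=x_i-\alpha_i$. Inside $\bar K[H]$, form the ring
\[
 B=K[H]\cap\bar R[u],
\]
where $\bar R[u]$ is generated by the $u_i$, together with their inverses if $A=\GG_m$. Let $P=\spec B$.

\begin{lemma}\label{lem:root}
\leavevmode
\begin{enumerate}
\item The scheme $P$ is normal and of finite type over $R$, with generic fiber $H_K$. Translation extends to an action of $H$ on $P$.
\item The stack $\cR=[P/H]$ has finite inertia and coarse space $\spec R$, and $\cR\to\spec R$ is birational.
\item Let $R'\supseteq R$ be a normal domain. A point $\beta\in H(K')$ extends to an $R'$-point of $P$ if and only if each $\beta_i$ represents the image of $\delta_i$ in $Q_A(R')$.
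\item A dominant morphism $\cT\to\spec R$ from a normal stack lifts to $\cR$ if and only if $\cT$ is covered by charts on which all the $\delta_i$ are Cartier. The lift is unique up to unique isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose a finite normal extension $L/K$ containing the $\alpha_i$. The ring $R_L=L\cap\bar R$ is finite over $R$ by excellence. Put $C=R_L[u]$, so that $B=K[H]\cap C$. Then $B$ is normal and $B\otimes_RK=K[H]$.

Let $F_i\in K[H]$ be the norm of $u_i\in L[H]$. Every conjugate of $u_i$ is a translate of $u_i$ by an element of $A(R_L)$. So for $A=\GG_a$, the element $F_i$ is a monic polynomial in $u_i$ over $R_L$. For $A=\GG_m$, it is a unit of $R_L$ times a positive power of $u_i$. Hence the $F_i$, with their inverses if $A=\GG_m$, generate an $R$-subalgebra of $B$ over which $C$ is finite. It follows that $B$ is of finite type over $R$ and that $C$ is finite over $B$. The coaction of $H$ preserves $K[H]$ and $C$. Since $\ZZ[H]$ is a free $\ZZ$-module, it preserves their intersection.

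(2) The scheme $P'=\spec C$ is a trivial $H$-torsor over $R_L$, and $P'\to P$ is finite, surjective, and equivariant. The composition
\[
 H\times P'\cong P'\times_{R_L}P'\to P'\times_RP'\to P\times_RP
\]
is finite, and it factors through the surjection $H\times P'\to H\times P$. So the affine morphism $H\times P\to P\times_RP$ is universally closed, hence finite. Thus $\cR$ has finite diagonal over $R$.

The finite surjection $\spec R_L\to\cR$ shows that the coarse space of $\cR$ is finite over $R$. Its coordinate ring is $B^H=B\cap K=R$. After inverting a non-zero element of $R$, we have $\alpha_i\in A(\bar R)$ for all $i$, and then $P=H_R$ and $\cR=\spec R$.

(3) If $\beta-\alpha\in H(\bar R')$, evaluation at $\beta$ maps $C$ into $\bar R'$, so it maps $B$ into $K'\cap\bar R'=R'$. Conversely, if it maps $B$ into $R'$, then it maps $C$ into $\bar R'$, because $C$ is integral over $B$. This says that $\beta-\alpha\in H(\bar R')$.

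(4) Uniqueness follows from birationality and Lemma \ref{lem:isom}. Existence is therefore smooth local on $\cT$. A morphism to $\cR$ lifts smooth locally to $P$, so (3) applies.
\end{proof}

We call $\cR$ the \emph{root} of $\spec R$ along $\delta_1,\dots,\delta_r$. By (4), its formation commutes with smooth base change. For $A=\GG_a$, it depends only on the submodule of $W(R)$ generated by the $\delta_i$. The uniqueness in (4) makes all cocycle conditions automatic, so roots glue in the following two situations.

First, a $\QQ$-Cartier $\QQ$-divisor $\Delta$ on a normal algebraic space $X$ is locally an element of $Q_{\GG_m}(R)$. Gluing gives the \emph{multiplicative root} $\sqrt{\Delta/X}$. This is the familiar stack attached to a $\QQ$-Cartier divisor; compare \cite{AH}. Second, a \emph{polar module} on a normal stack $\Y$ is a coherent sheaf $M$ together with $R$-linear injections $M(R)\to W(R)$ for all charts $\spec R\to\Y$, compatible with smooth morphisms of charts. Gluing the roots along generators of the $M(R)$ gives the \emph{additive root} $\sqrt{M/\Y}$.

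By Lemma \ref{lem:root}(2), a root of either kind is a normal stack which is proper and birational over its base, with finite diagonal. If the base has finite inertia, so does the root, and their coarse spaces are the same.

The next lemma produces fractional divisors from a stack.

\begin{lemma}\label{lem:delta}
Let $\Z$ be a normal stack with finite inertia whose coarse space is the spectrum of a domain $R$. Let $E\to\Z$ be an $A$-torsor with a section $s$ over $\Z_K$. Suppose $E$ is trivial on some scheme which is finite and surjective over $\Z$. Then there is a unique $\delta(E,s)\in Q_A(R)$ with the following property. For every normal domain $R'\supseteq R$, every $R$-morphism $g\colon\spec R'\to\Z$, and every section $e$ of $g^*E$, the element $e-g^*s\in A(K')$ represents the image of $\delta(E,s)$ in $Q_A(R')$.

The hypothesis on $E$ always holds for $A=\GG_a$, and it holds Zariski locally on $\spec R$ for $A=\GG_m$.
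\end{lemma}
\begin{proof}
A scheme which is finite over $\Z$ is finite over $R$, which gives the last assertion. Embed the coordinate ring of a reduced dominant component of the given cover in $\bar R$. We get an $R$-morphism $\tau\colon\spec\bar R\to\Z$ and a section $e_0$ of $\tau^*E$. Let $\delta$ be the class of $e_0-\tau^*s$ in $A(\bar K)/A(\bar R)$. This is the only possible choice.

Given $g$, choose any embedding $\bar K\to\bar K'$ over $K$. Then $\tau$ and $g$ induce two $R$-morphisms $\spec\bar R'\to\Z$. They are isomorphic over $\bar K'$, since a coarse space morphism is bijective on geometric points. Their isomorphism scheme is finite over the integrally closed ring $\bar R'$, so they are isomorphic over $\bar R'$. An isomorphism between them identifies the two pullbacks of $(E,s)$. Hence $e_0-\tau^*s$ and $e-g^*s$ agree modulo $A(\bar R')$. Taking $g=\tau$ and letting the embedding range over $\Aut(\bar K/K)$ shows that $\delta$ is invariant.
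\end{proof}

\begin{corollary}\label{cor:polar}
For $\Z$ as in Lemma \ref{lem:delta}, let $M$ be the torsion submodule of $H^1(\Z,\cO)$. Then $M$ is finitely generated, and $\delta$ induces an $R$-linear injection $M\to W(R)$ compatible with smooth base change. Let $c_1,\dots,c_r$ generate $M$, and let $\cR$ be the root of $\spec R$ along their images. Then $\Z\to\spec R$ lifts to $\cR$, and each $c_i$ is pulled back from $H^1(\cR,\cO)$.
\end{corollary}
\begin{proof}
Higher direct images of coherent sheaves under proper morphisms of Noetherian stacks are coherent \cite[Theorem 1.2]{Olsson}, so $M$ is finitely generated. Its elements are the classes of those $\GG_a$-torsors $E$ which have a section $s$ over $\Z_K$. The section is unique up to $H^0(\Z_K,\cO)=K$, so the image of $\delta(E,s)$ in $W(R)$ depends only on $E$. Linearity and compatibility with base change follow from the property characterizing $\delta$. If the image is zero, we can choose $s$ with $\delta(E,s)=0$. Then $s$ is regular on every chart of $\Z$, so $E$ is trivial.

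Now let $E$ be the torsor under $H=\GG_a^r$ with class $(c_1,\dots,c_r)$, and choose a generic section $s$. Form $P$ using the $r$ resulting fractional divisors. The map $e\mapsto e-s$ is an equivariant morphism $E_K\to H_K$. By Lemmas \ref{lem:delta} and \ref{lem:root}(3), it extends on each chart of $E$ to a morphism to $P$. These extensions are unique, so they give an equivariant morphism $E\to P$. Dividing by $H$, we obtain $\Z\to\cR$, and $E$ is the pullback of the torsor $P\to\cR$.
\end{proof}

The following lemma is the reason the tower terminates. Recall that a $\GG_a$-torsor on a stack induces a homomorphism from the stabilizer of each geometric point to $\GG_a$.

\begin{lemma}\label{lem:dvr}
Let $\Z$ be a normal stack with finite inertia whose coarse space is the spectrum of a discrete valuation ring $R$. Suppose the closed fiber $\Z_0$ is reduced, and let $N$ be its geometric stabilizer. Let $t$ be a uniformizer, and let $M$ be the torsion submodule of $H^1(\Z,\cO)$.
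\begin{enumerate}
\item If $M=0$, then $\Z\to\spec R$ is a gerbe.
\item Every $c\in M\smallsetminus tM$ induces a non-zero homomorphism $N\to\GG_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both fibers of $\Z$ are reduced and have one point, so they are gerbes over fields \cite[Tag 06RC]{stacks}. These fields are $K$ and $\kappa'=H^0(\Z_0,\cO)$. The stack $\Z$ is flat over $R$, and multiplication by $t$ gives exact sequences
\[
 0\to R/t\to\kappa'\to M[t]\to0,\qquad
 0\to H^1(\Z,\cO)/t\to H^1(\Z_0,\cO).
\]

If $M=0$, then $\kappa'=R/t$. The diagonal $\Z\to\Z\times_R\Z$ is thus faithfully flat over each point of $\spec R$, so it is faithfully flat by the fiberwise criterion. A morphism of finite presentation which is faithfully flat and has faithfully flat diagonal is a gerbe. This proves (1).

For (2), note that $M\cap tH^1(\Z,\cO)=tM$. So $c$ has non-zero image in $H^1(\Z_0,\cO)$. By flat base change,
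\[
 H^1(\Z_0,\cO)\otimes_{\kappa'}\overline{\kappa'}=H^1(BN,\cO)=\Hom(N,\GG_a).\qedhere
\]
\end{proof}

Our last lemma is used only to compare the hypotheses of Theorem \ref{thm:main} with those of \cite{GS}.

\begin{lemma}\label{lem:separated}
An irreducible separated stack $\X$ with finite generic stabilizer has finite inertia.
\end{lemma}
\begin{proof}
The inertia is proper. If it is not finite, the stabilizer of some geometric point $z\colon\spec k\to\X$ contains a non-zero abelian variety $J$. Using an atlas, extend $z$ to a dominant morphism $\tilde z\colon\spec R\to\X$, where $(R,\mathfrak m)$ is a complete Noetherian local domain with residue field $k$. Let $z_n$ be its restriction to $R/\mathfrak m^n$. Let $C\subseteq J(k)$ be a subgroup of prime order $\ell$ invertible in $k$.

Suppose $C\to\Aut(z)$ has been lifted to $\Aut(z_n)$. The isomorphism classes of lifts of $z_n$ to $R/\mathfrak m^{n+1}$ form an affine space under $T_z\otimes\mathfrak m^n/\mathfrak m^{n+1}$, where $T_z$ is the tangent space of $\X/S$ at $z$. The abelian variety $J$ acts trivially on $T_z$, so $C$ acts on this affine space by translations. Since $\ell$ is invertible, it acts trivially. Hence the elements of $C$ lift to automorphisms of $z_{n+1}$. The resulting extension of $C$ by a $k$-vector space splits, so the homomorphism lifts as well.

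In the limit, $C$ embeds in $\Aut(\tilde z)$. Since the inertia is separated, $C$ embeds in the generic stabilizer. This is impossible for large $\ell$.
\end{proof}

\section*{Proof of Theorem \ref{thm:main}}

We first construct $f_0$. Let $\cD\subseteq\X$ be the reduced preimage of $D$. It is Cartier because $\X$ is regular. Apply Lemma \ref{lem:delta}, \'etale locally on $X$, to the $\GG_m$-torsor of generators of $\cO(-\cD)$ and its rational section $1$. We obtain a $\QQ$-Cartier $\QQ$-divisor whose pullback to $\X$ is $\cD$. Comparing multiplicities shows that this divisor is $\Delta$. So $\Y_0=\sqrt{\Delta/X}$ is defined, and $\pi$ lifts to $f_0\colon\X\to\Y_0$ by Lemma \ref{lem:root}(4).

Suppose we have constructed $f_j\colon\X\to\Y_j$, where $\Y_j$ is normal, has finite inertia and coarse space $X$, and is birational to $X$. For a chart $\spec R\to\Y_j$, put $\X_R=\X\times_{\Y_j}\spec R$. This stack is smooth over $\X$, so it is regular. The morphism $\X_R\to\X\times_X\spec R$ is a base change of the diagonal of $\Y_j\to X$, so it is finite. Hence $\X_R$ has finite inertia, and its coarse space is normal and finite over $R$. Over the dense open subspace of $X$ where $\Y_j=X$, this coarse space agrees with $\spec R$ by flat base change. All generic points of $\X_R$ lie over that subspace. Since $R$ is normal, the coarse space of $\X_R$ is $\spec R$.

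Corollary \ref{cor:polar} now shows that the torsion subsheaf $M_j$ of $R^1f_{j*}\cO_\X$ is a polar module. It also shows that $f_j$ lifts over each chart to $\Y_{j+1}=\sqrt{M_j/\Y_j}$. The lifts are unique, so they glue to $f_{j+1}$. This constructs the tower. It commutes with smooth base change on $X$, because this is true of $\Delta$, of higher direct images and their torsion subsheaves, and of roots.

Next, suppose $f_j$ is a gerbe over an open subspace $X'\subseteq X$. For a chart $\spec R$ lying over $X'$ and a non-zero $t\in R$, we have $H^0(\X_R,\cO/t)=R/t$. So $H^1(\X_R,\cO)$ has no $t$-torsion. Thus $M_j=0$ over $X'$, and the tower is constant over $X'$ from stage $j$ onward. Since $\Y_0=X$ away from $D$, every $f_j$ is a gerbe near each point of codimension at most $1$ outside $D$.

Now let $\xi$ be the generic point of $D_i$. Fix a geometric point $z$ of $\X$ over $\xi$, with stabilizer $G_i$, and set
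\[
 N_j=\ker\bigl(G_i\to\Aut_{\Y_j}(f_j(z))\bigr).
\]
These form a decreasing sequence of normal subgroup schemes of $G_i$. The quotient $N_j/N_{j+1}$ embeds in a relative stabilizer of $\Y_{j+1}\to\Y_j$, hence in some $\GG_a^r$. We claim that $N_{j+1}\ne N_j$ whenever $f_j$ is not a gerbe near $\xi$.

Since big open subsets of $X$ and $\Y_j$ correspond, there is a chart $\spec R\to\Y_j$ with a prime $\mathfrak p$ of height $1$ over $\xi$. Let $t$ be a uniformizer of $R_{\mathfrak p}$, and put $\Z=\X_R\times_R\spec R_{\mathfrak p}$. The stabilizer of its closed fiber is $N_j$, up to extension of the ground field. Because $\Delta$ is Cartier on $\Y_j$, its pullback to $R_{\mathfrak p}$ is $a\cdot\operatorname{div}(t)$ for an integer $a\ge1$. Its pullback to $\Z$ equals that of $\cD$, which is reduced. So $a=1$, and the closed fiber of $\Z$ is reduced.

If $\Z$ were a gerbe over $R_{\mathfrak p}$, then $f_j$ would be a gerbe near $\xi$, by spreading out and smooth descent. So $M_j(R)_{\mathfrak p}\neq0$ by Lemma \ref{lem:dvr}(1). By Nakayama's lemma, any generating set of $M_j(R)$ contains an element $c$ which is not in $tM_j(R)_{\mathfrak p}$. By Lemma \ref{lem:dvr}(2), $c$ induces a non-zero homomorphism $N_j\to\GG_a$. By Corollary \ref{cor:polar}, $c$ is pulled back from $\Y_{j+1}\times_{\Y_j}\spec R$, so this homomorphism vanishes on $N_{j+1}$. The claim follows.

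Since $G_i$ is finite, there is a least $n$ for which $f_n$ is a gerbe near $\xi$, and
\[
 G_i\supseteq N_0\supsetneq N_1\supsetneq\cdots\supsetneq N_n.
\]
The relative inertia of $f_n$ is finite and flat near $\xi$, so $|N_n|=|G_\eta|$. If $G_i$ is linearly reductive, it has no non-trivial unipotent subquotient, so $n=0$. Otherwise $p_i>0$, and each of the $n$ quotients $N_j/N_{j+1}$ has order divisible by $p_i$. Then $p_i^n$ divides $|G_i|/|G_\eta|$. In both cases, $n\le m$.

We conclude that $f_m$ restricts to a gerbe $\cG$ over a big open substack of $\Y_m$. Since $\X$ is regular with finite inertia and coarse space $X$, it is a canonical stack of $\cG$. By Theorem \ref{thm:purity}, it is the only one. If $G_\eta$ is trivial, then the finite flat relative inertia of $\cG$ is trivial, so $\cG$ is a big open substack of $\Y_m$ and $\X\cong\Y_m^\can$. This proves Theorem \ref{thm:main}.

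\begin{proof}[Proof of Corollary \ref{cor:determined}]
Let $X'$ be the given neighborhood. The data determine $\Y_m$ over $X'$, and hence $\X$ over $X'$. Over a big open subspace of $X\smallsetminus D$, we have $\X=X$. So two stacks with the same data are isomorphic over each of these two open subspaces. The isomorphisms glue by Lemma \ref{lem:isom}, as both are generically the identity of $X$. The union of the two subspaces is big, so Theorem \ref{thm:purity} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
The only big open subscheme of $X$ is $X$, so $f_m$ is an isomorphism. Conversely, an iterated root of $X$ is normal, with finite inertia, trivial generic stabilizer, and coarse space $X$. Its regular locus is a big open substack, so it is the whole stack.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:group}]
The common quotient $X$ is the spectrum of a complete Noetherian local ring, so we may take $S=X$. Both quotient stacks are regular, since they have a flat cover by $V$. Both are thus canonical stacks of $X$, so they are isomorphic over $X$. The groups $G$ and $G'$ are the stabilizers of their closed points.
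\end{proof}

\section*{A local description of the additive roots}

In characteristic $p$, the additive roots of Theorem \ref{thm:main} are given by Artin--Schreier systems whose matrix is allowed to be singular. For a vector $x$, write $x^{(p)}$ for the vector of $p$-th powers of its entries.

\begin{theorem}\label{thm:local}
In Theorem \ref{thm:main}, suppose $S$ is an $\mathbb F_p$-scheme, and let $\spec R\to\Y_j$ be a chart. There are an $r\times r$ matrix $\Lambda$ over $R$ and a vector $b\in K^r$ such that
\[
 \Y_{j+1}\times_{\Y_j}\spec R=[\spec B/\GG_a^r],
\]
where $B$ is the integral closure of $R[y_1,\dots,y_r]$ in $K[x_1,\dots,x_r]$, for $y=x^{(p)}-\Lambda x-b$.

Equivalently, let $\Gamma\subseteq\GG_{a,R}^r$ be the kernel of $\varphi(x)=x^{(p)}-\Lambda x$, a finite flat group scheme of order $p^r$. Then the root is the normalization of the classifying stack $B\Gamma$ in the $K$-point given by the torsor $\varphi(x)=b$.
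\end{theorem}
\begin{proof}
Let $\alpha\in\bar K^r$ represent generators of $M_j(R)\subseteq W(R)$. Pushing a generically trivialized $\GG_a$-torsor out along the Frobenius of $\GG_a$ replaces $\delta(E,s)$ by its $p$-th power. So $M_j(R)$ is stable under taking $p$-th powers. We may therefore write
\[
 \alpha^{(p)}=\Lambda\alpha+b+w
\]
with $\Lambda$ a matrix over $R$, $b\in K^r$, and $w\in\bar R^r$.

The homomorphism $\varphi$ is finite and free of degree $p^r$, with a basis given by the monomials having all exponents less than $p$. Hence $w=\varphi(v)$ for some $v\in\bar R^r$. Replacing $\alpha$ by $\alpha-v$, we have $\varphi(\alpha)=b$. With $u=x-\alpha$, this gives $y=\varphi(u)$. So $\bar R[u]$ contains $R[y]$ and is integral over it. Since $\bar R[u]$ is normal, $K[x]\cap\bar R[u]$ is the integral closure of $R[y]$ in $K[x]$. This is the first description.

The morphism $y\colon\spec B\to\Aff^r_R$ is finite. It is equivariant when $\GG_a^r$ acts on the target through $\varphi$, and the quotient of the target by that action is $B\Gamma$. So the root is normal and finite over $B\Gamma$, with generic fiber $\spec K$. This gives the second description.
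\end{proof}

\begin{remark}
Conversely, any two solutions of a system $x^{(p)}-\Lambda x=b$ differ by an element of $\bar R^r$. So every such system defines fractional principal parts, and the proof above describes the root along them. For $r=1$ and $\Lambda=1$, the root is the quotient by $\ZZ/p$ of the normalized cover $x^p-x=b$, which is the local model studied in \cite{Kobin1}. For $r=1$ and $\Lambda=0$, the group $\Gamma$ is $\alpha_p$.
\end{remark}

\section*{Examples, counterexamples, and a question}

The examples in \cite{GS} of different stacks with the same coarse space and stabilizers already show that singular or non-separated stacks behave differently. The examples below account for each of the ways in which the conclusion of Theorem \ref{thm:main} differs from that of \cite[Theorem 1]{GS}. Except in Example \ref{eg:grass}, we work over an algebraically closed field $k$ of characteristic $p>0$.

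\begin{example}[Additive roots are needed, and $m$ is sharp]\label{eg:sharp}
For $n>0$ prime to $p$, consider the root of $\spec k[t]$ given by $x^p-x=t^{-n}$. It has one stacky point, with stabilizer $\ZZ/p$ and ramification index $p$. The ramification jump $n$ can be read from the universal cover of its henselization at that point. So these stacks are pairwise non-isomorphic, although they have the same $X$, $\Delta$, and stabilizers (see \cite{Kobin1}).

Now let $C\to\mathbb P^1$ be a $\ZZ/p^n$-cover of smooth curves with a totally ramified point, and let $\X=[C/(\ZZ/p^n)]$. Then $m=n$. Any presentation of $\X$ by multiplicative and additive roots, in any order, filters $\ZZ/p^n$ with subquotients that embed in tori or in vector groups, respectively. The former are trivial, and the latter are killed by $p$. So at least $n$ additive roots are required.
\end{example}

\begin{example}[The tower must leave the Deligne-Mumford category]
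Let $q\ge4$ be a power of $p$, and let $\X=[\Aff^2/\SL_2(\mathbb F_q)]$. Suppose $f\colon\X\to\Y$ is an isomorphism over a big open subspace of $X$, where $\Y$ is an iterated root of $X$. We show that $\Y$ cannot be Deligne-Mumford.

The stabilizers of $\Y$ are solvable and $\SL_2(\mathbb F_q)$ is perfect, so $f$ kills the stabilizer of the origin. A transvection $\sigma$ fixes a line $L$ pointwise, so $f(\sigma)$ is a section over $L$ of the inertia of $\Y$. If this inertia were unramified, its identity section would be open and closed. Then $f(\sigma)$, being trivial at the origin, would be trivial on all of $L$. But $f$ is an isomorphism near the generic point of $L$.
\end{example}

\begin{example}[The coarse space need not have a canonical stack]\label{eg:nocan}
Let $V=\Aff^4$. Let $G$ be the Frobenius kernel of the three-dimensional group generated by the transformations
\[
 y\mapsto(ay_1,a^{-1}y_2,by_3,b^{-1}y_4),\qquad
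 y\mapsto(y_1+\lambda y_3,\ y_2,\ y_3,\ y_4-\lambda y_2).
\]
The three corresponding vector fields are generically independent, so $G$ has order $p^3$ and acts generically freely. The invariants $x_i=y_i^p$ and $z=y_1y_2+y_3y_4$ give a finite morphism of degree $p^3$ from $V$ to the hypersurface
\[
 X=\{z^p=x_1x_2+x_3x_4\}.
\]
This hypersurface is singular exactly at the origin, so it is normal. It is therefore the coarse space of the smooth stack $[V/G]$.

Suppose $X^\can$ exists. By uniqueness, it agrees with $X$ away from the origin. By Theorem \ref{thm:purity}, $V\to X$ lifts to $\rho\colon V\to X^\can$. This is a finite dominant morphism between regular stacks, so it is flat. Let $\cE=\rho_*\cO_V$. By \eqref{eq:end},
\[
 \Gamma(X\smallsetminus0,\sEnd(\cE))=\Gamma(V,\rho^*\cE^\vee).
\]
This is a projective $k[V]$-module, so it has depth $4$ at the origin of $X$. A vector bundle on the punctured spectrum of a complete intersection local ring of dimension at least $4$ is free if its module of endomorphisms has depth at least $4$ \cite[Theorem 2.3]{Ces}. Hence $V\to X$ is flat over the origin. This forces $X$ to be regular there, a contradiction.
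\end{example}

\begin{example}[The gerbe need not extend]
In \cite{GS}, generic stabilizers are handled by expressing $\X$ as a gerbe over a smooth stack with trivial generic stabilizer. This is not possible in general. Let $\alpha_p^2$ act on $\spec k[x_1,x_2,z]$ by $z\mapsto z+a_1x_1+a_2x_2$, and let $\X$ be the quotient stack. Its coarse space is $X=\spec k[x_1,x_2,z^p]$. Away from the line $x_1=x_2=0$, it is a gerbe over $X$ with stabilizers of order $p$. Along the line, its stabilizers have order $p^2$.

Suppose $\X$ is a gerbe over a stack $\Y$ with finite inertia and trivial generic stabilizer. Then $\Y$ is regular with coarse space $X$, and it agrees with $X$ away from the line. By Theorem \ref{thm:purity}, $\Y=X$. This contradicts the jump in the order of the stabilizers.
\end{example}

\begin{example}[The stabilizers must be finite]\label{eg:grass}
Over $\mathbb C$, consider the smooth stacks
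\[
 [\Hom(\mathbb C^2,\mathbb C^5)/\SL_2]\qquad\text{and}\qquad[\Hom(\mathbb C^3,\mathbb C^5)/\SL_3].
\]
Both have as good moduli space the affine cone over $\mathrm{Gr}(2,5)\cong\mathrm{Gr}(3,5)$, and both agree with this cone away from its vertex. The preimages of the vertex have codimension $4$ and $3$, respectively. The stacks are not isomorphic, since their largest stabilizers are $\SL_2$ and $\SL_3$. So a smooth stack with trivial generic stabilizer is not determined by its good moduli space and a big open substack.
\end{example}

Like \cite[Theorem 1]{GS}, Theorem \ref{thm:main} reconstructs a stack from its ramification data, but does not say which data occur. In dimension $1$, every tower gives a regular stack by Corollary \ref{cor:curves}. In higher dimension this already fails for tame roots, as shown in \cite{GS}. We leave open the following extension of \cite[Question 1]{GS}.

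\begin{question}
Which towers of multiplicative and additive roots over a normal algebraic space have a canonical stack?
\end{question}

\end{document}
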